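\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ext}{\mathsf{P}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\dd}{\mathop{}\!d}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title{Singular minimisers for the fractional one-phase problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We combine a differential Harnack inequality for antisymmetric functions with explicit barriers to construct singular minimisers for the \emph{fractional one-phase problem}, also known as the thin one-phase problem. More precisely, for every $s\in(0,1)$ and every $n\geqslant 20$ we find a non-flat cone in $\R^n$ that carries a positive $s$-harmonic function with zero exterior data and constant fractional normal derivative, and we prove that this function is a global minimiser of the energy.

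In particular, the critical dimension in the regularity theory for this free boundary problem is finite, and it is at most $20$ for every $s$.
\end{abstract}

\maketitle

\section{Introduction and results}

The subject of this paper is the nonlocal overdetermined problem
\begin{equation}\label{eq:over}
\begin{cases}
(-\Delta)^s u=0,\quad u>0 &\text{in }\Omega,\\
u=0 &\text{in }\R^n\setminus\Omega,\\
u/d^s=1 &\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $s\in(0,1)$, $d$ is the distance to $\partial\Omega$, and the last condition is meant as a limit from inside $\Omega$. We ask whether its energy minimising solutions can be singular.

In bounded domains, overdetermined problems for the fractional Laplacian are very rigid. Balls are the only solutions of the fractional Serrin problem \cite{FJ} and of the semilinear fractional parallel surface problem \cite{DPTV}. Both theorems rest on maximum principles and Hopf-type lemmas for antisymmetric functions. Problem \eqref{eq:over} is the blow-up of the fractional Serrin problem at a boundary point. It is also the Euler--Lagrange equation of the functional of Caffarelli, Roquejoffre and Sire \cite{CRS}, the nonlocal analogue of the Alt--Caffarelli functional \cite{AC}. Here rigidity would mean that the half-space solutions $(x\cdot e)_+^s$ are the only non-zero homogeneous minimisers, and this property decides whether minimising free boundaries are regular. We show that it fails.

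Let us state the results. We write
\[
\cE(u,v)=\frac{c_{n,s}}2\iint_{\R^n\times\R^n}\frac{(u(x)-u(z))(v(x)-v(z))}{|x-z|^{n+2s}}\dd x\dd z,
\qquad c_{n,s}=\frac{s4^s\Gamma(\frac n2+s)}{\pi^{n/2}\Gamma(1-s)},
\]
for the bilinear form of $(-\Delta)^s$. The energy of \eqref{eq:over} is $\cE(u,u)+\Gamma(1+s)^2|\{u>0\}|$. It is infinite for global solutions, so one works with its increments. A function $u\in H^s_{\rm loc}(\R^n)$ with $0\leqslant u\leqslant C(1+|x|)^s$ is a \emph{global minimiser} if
\begin{equation}\label{eq:min}
\cE(\varphi,\varphi)+2\cE(u,\varphi)+\Gamma(1+s)^2\int_{\R^n}\big(\chi_{\{u+\varphi>0\}}-\chi_{\{u>0\}}\big)\dd x\geqslant0
\end{equation}
for every compactly supported $\varphi\in H^s(\R^n)$.

\begin{thm}\label{thm:main}
Let $s\in(0,1)$ and $n\geqslant20$. There exist $\beta\in[\frac{32}{5n},\frac{80}{7n}]$ and a continuous function $u:\R^n\to[0,\infty)$, homogeneous of degree $s$, such that, with $\alpha=1-\beta$,
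\[
\{u>0\}=\Omega:=\big\{(x',x'')\in\R^{n-8}\times\R^8\text{ s.t. }\beta|x'|^2>\alpha|x''|^2\big\}
\]
and the following hold.
\begin{enumerate}[(i)]
\item The function $u$ solves \eqref{eq:over}, the last condition being satisfied on $\partial\Omega\setminus\{0\}$.
\item The function $u$ is a global minimiser, and \eqref{eq:min} is strict unless $\varphi=0$.
\end{enumerate}
\end{thm}

No symmetry is required of $\varphi$. We also obtain minimality for the extended functional in $\R^n\times(0,\infty)$ that is used in \cite{CRS}, see Proposition~\ref{prop:cal}.

A free boundary point is \emph{singular} if $\partial\{u>0\}$ is not a $C^1$ hypersurface near it. The \emph{critical dimension} $n_s^*$ is the least $n$ for which there is a non-zero homogeneous global minimiser other than a half-space solution.

\begin{cor}\label{cor:dim}
For every $s\in(0,1)$ we have $n_s^*\leqslant20$. Moreover, for every $n\geqslant20$ there is a global minimiser in $\R^n$ whose singular set is a linear subspace of dimension $n-20$.
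\end{cor}

In the local case $s=1$, homogeneous minimisers are flat for $n\leqslant4$ by \cite{CJK,JS}, and De Silva and Jerison \cite{DSJ} found a singular one in $\R^7$. Homogeneous solutions of the local problem on cones such as $\Omega$ were studied in \cite{Hong}. For $s\in(0,1)$, the regularity of flat free boundaries was proved in \cite{DSR,DSSS}. The bound $n_s^*\geqslant3$, and with it the fact that the singular set has dimension at most $n-3$, is due to \cite{DSS} for $s=1/2$ and to \cite{EKPSS} in general. Fern\'andez-Real and Ros-Oton \cite{FRRO} derived the stability condition for \eqref{eq:over} and showed that axially symmetric stable homogeneous solutions are flat for $n\leqslant5$. To the best of our knowledge, no singular minimiser was known for any $s\in(0,1)$ in any dimension, so that even the finiteness of $n_s^*$ was open. We do not determine $n_s^*$, and we do not expect the number $20$ to be optimal.

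The corresponding question for the fractional perimeter has recently been answered. After the study of nonlocal Lawson cones in \cite{DdPW}, singular minimising cones were obtained in \cite{NP,Pal,dPW}. Those results do not apply to \eqref{eq:over}. The fractional mean curvature of a set is an explicit integral, while the boundary condition in \eqref{eq:over} involves the solution of a Dirichlet problem. A barrier must therefore satisfy a differential inequality up to the free boundary, where the second derivatives of $u$ are of size $d^{s-2}$ and the first derivatives are only of size $d^{s-1}$.

We deal with this through the antisymmetric functions $\partial_{x_1}U$ and $\partial_{x_n}U$, where $U=U(x,y)$ is the Caffarelli--Silvestre extension of $u$. For the first of them the estimate reads as follows.

\begin{prop}\label{prop:harnack}
The function $u$ in Theorem~\ref{thm:main} can be chosen so that $\partial_{x_1}U=2x_1W$, where $W$ is smooth and positive in $\R^n\times(0,\infty)$, and
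\[
\big(\alpha|x''|^2+\alpha y^2-\beta|x'|^2\big)\,\frac{\partial_{x_1}W}{x_1}\geqslant-10\,W\qquad\text{for }x_1\neq0,\ y>0 .
\]
\end{prop}

The positivity of $W$ is the linear growth from the plane of antisymmetry that appears in the Hopf-type lemma of \cite{DPTV}. Harnack inequalities for the quotient of an antisymmetric function by $x_1$ are proved in \cite{DTV,DKTV}, and, as in \cite{DKTV}, we use that this quotient solves an equation in two more dimensions. Proposition~\ref{prop:harnack} is instead a differential inequality in the spirit of Li and Yau \cite{LY}. Its constant is independent of $n$ and $s$, and its weight vanishes on the free boundary. Our barriers are designed so that all second derivatives of $U$ combine into exactly this weighted expression, or into its analogue for $\partial_{x_n}U$.

The remaining ingredients have classical origins. Proving minimality by a foliation on each side of the cone goes back to \cite{BDG}; that sub- and super-solutions suffice was used in \cite{DPP,DSJ}. We pass from the foliation to the energy inequality by Weierstrass's theory of fields of extremals, see \cite{AAC} and, for the fractional Laplacian, \cite{CEF}. The solution itself is found by separating variables in sphero-conal coordinates, see \cite{Vol}. No regularity theory for minimisers and no computer calculation is needed.

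The plan of the paper is the following. In Section~\ref{sec:cone} we fix the notation and construct $u$. Section~\ref{sec:harnack} contains the proof of Proposition~\ref{prop:harnack}, and the barriers are built in Section~\ref{sec:barriers}. In Section~\ref{sec:min} we complete the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:dim}. Two lemmas on ordinary differential equations are postponed to Appendix~\ref{sec:app}.

\section{A homogeneous solution}\label{sec:cone}

\subsection{Definitions and notation}
Let $\HH=\R^n\times(0,\infty)$, with points $X=(x,y)$. We denote by $\cX$ the space of functions in $H^1(\HH,y^{1-2s}\dd X)$ that vanish outside a bounded set. Their traces on $\{y=0\}$ belong to $H^s(\R^n)$. Set
\[
\cL=\frac14\Big(\Delta+\frac{1-2s}{y}\partial_y\Big),\qquad k_s=\frac{2^{1-2s}\Gamma(1-s)}{\Gamma(s)},
\]
and let $\Ext v(\cdot,y)$ be the convolution of $v$ with the probability density proportional to $y^{2s}(|x|^2+y^2)^{-n/2-s}$. We use the following facts from \cite{CS,CaSi}. If $v\in H^s(\R^n)$, or if $|v|\leqslant C(1+|x|)^s$, then $\cL\Ext v=0$ in $\HH$ and
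\begin{equation}\label{eq:DtN}
-y^{1-2s}\partial_y\Ext v\to k_s(-\Delta)^sv\qquad\text{as }y\to0,
\end{equation}
locally uniformly in any open set where $v$ is smooth. If $v\in H^s(\R^n)$, then
\begin{equation}\label{eq:isom}
\int_\HH y^{1-2s}\nabla\Ext v\cdot\nabla\Phi\dd X=k_s\,\cE(v,\Phi(\cdot,0))\qquad\text{for }\Phi\in\cX\text{ and for }\Phi=\Ext v .
\end{equation}

Throughout the paper,
\[
h=\frac s2,\qquad \nu=\frac n2\geqslant10,\qquad p=\nu-4,\qquad q=4 .
\]
The aperture of the cone is described by a parameter $\delta$:
\begin{equation}\label{eq:delta}
-\frac45\leqslant\delta\leqslant\frac{12}7,\qquad \alpha=\frac{p-\delta}\nu,\qquad\beta=\frac{q+\delta}\nu .
\end{equation}
Thus $\alpha+\beta=1$, $p\beta-q\alpha=\delta$, $\alpha\geqslant3/7$, and $\beta$ lies in the interval stated in Theorem~\ref{thm:main}. We also put $\omega(\lambda)=(\alpha+\lambda)(\beta-\lambda)$.

The solution and the barriers depend only on
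\[
A=|x'|^2,\qquad B=|x''|^2,\qquad Y=y^2,
\]
and we use the same letter for a function of $X$ and for the corresponding function of $(A,B,Y)$. Subscripts $A,B,Y$ denote partial derivatives, and $R=A+B+Y$. In these variables
\[
\cL=A\partial_A^2+p\,\partial_A+B\partial_B^2+q\,\partial_B+Y\partial_Y^2+(1-s)\partial_Y,
\]
and $\cL(fg)=f\cL g+g\cL f+2\langle f,g\rangle$, where $\langle f,g\rangle=Af_Ag_A+Bf_Bg_B+Yf_Yg_Y$. If $f$ is homogeneous of degree $k$ in $(A,B,Y)$, then $\langle R,f\rangle=kf$.

\subsection{Separation of variables}
For $R>0$, define $\xi\in[0,\alpha]$ and $\eta\in[0,\beta]$ by the identity
\begin{equation}\label{eq:poly}
A\lambda(\lambda-\beta)+B\lambda(\lambda+\alpha)+Y(\lambda+\alpha)(\lambda-\beta)=R(\lambda+\xi)(\lambda-\eta).
\end{equation}
The roots lie in these intervals because the left-hand side equals $\alpha A$, $-\alpha\beta Y$ and $\beta B$ at $\lambda=-\alpha$, $0$ and $\beta$. The same three values give
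\begin{equation}\label{eq:coords}
\alpha-\frac AR=\xi-\eta+\frac{\xi\eta}\alpha,\qquad
\beta-\frac BR=\eta-\xi+\frac{\xi\eta}\beta,\qquad
\frac YR=\frac{\xi\eta}{\alpha\beta}.
\end{equation}
On $\{Y=0\}$, the numbers $\eta$ and $\xi$ are the positive and negative parts of $(\beta A-\alpha B)/R$. Hence $D:=\xi+\eta$ takes values in $(0,1]$ on the set
\[
\cO=[0,\infty)^3\setminus\{Y=0,\ \beta A=\alpha B\}.
\]
Therefore $\xi$ and $\eta$ are smooth on $\cO$, up to its faces. Differentiating \eqref{eq:poly}, we find
\begin{equation}\label{eq:der}
\begin{aligned}
RD\,\eta_A&=\eta(\beta-\eta),& RD\,\eta_B&=-\eta(\alpha+\eta),& RD\,\eta_Y&=\omega(\eta),\\
RD\,\xi_A&=-\xi(\beta+\xi),& RD\,\xi_B&=\xi(\alpha-\xi),& RD\,\xi_Y&=\omega(-\xi).
\end{aligned}
\end{equation}

From now on $\delta$, the numbers $e_\pm$ and the positive analytic functions $f_\pm$ are those given by Lemma~\ref{lem:eigen}. Let $E(\lambda)=\lambda^sf_+(\lambda)$ for $\lambda\in(0,\beta]$ and $E(\lambda)=f_-(-\lambda)$ for $\lambda\in[-\alpha,0)$. Since $e_+-e_-=s\delta$, the two equations in \eqref{eq:eigen} become the single equation
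\begin{equation}\label{eq:heun}
\mathcal TE:=\lambda\omega E''+\big((1-s)\omega+\lambda(\delta-\nu\lambda)\big)E'=-\big(h(\nu-h)\lambda+e_-\big)E .
\end{equation}
We define $U(0)=0$ and
\begin{equation}\label{eq:U}
U=(4\alpha\beta)^{-h}R^h\,\eta^sf_+(\eta)f_-(\xi),\qquad u=U(\cdot,0).
\end{equation}
The function $U$ is continuous in $\overline\HH$ and homogeneous of degree $s$ in $X$. It is positive exactly in $\HH\cup(\Omega\times\{0\})$, and there it is a smooth function of $(A,B,Y)$. As $\eta\geqslant\beta Y/R$ by \eqref{eq:coords}, there is $c>0$ such that
\begin{equation}\label{eq:lower}
U(X)\geqslant c\,y^{2s}|X|^{-s}.
\end{equation}

\begin{lem}\label{lem:cone}
We have $\cL U=0$ in $\HH$, the function $y^{1-2s}|\nabla U|^2$ is integrable on bounded subsets of $\HH$, and $U=\Ext u$. Moreover, Theorem~\ref{thm:main}(i) holds.
\end{lem}

\begin{proof}
By continuity it suffices to check the equation where $A,B,Y>0$. Write $(A_1,A_2,A_3)=(A,B,Y)$ and $(c_1,c_2,c_3)=(-\alpha,\beta,0)$. Let $\lambda$ be either of the functions $\eta$ and $-\xi$, and put $S_k=\sum_iA_i(\lambda-c_i)^{-k}$. Then $S_1=0$ by \eqref{eq:poly}, and differentiation gives
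\[
\partial_i\lambda=\frac1{(\lambda-c_i)S_2},\qquad
\partial_i^2\lambda=-\frac2{(\lambda-c_i)^3S_2^2}+\frac{2S_3}{(\lambda-c_i)^2S_2^3}.
\]
Thus $\sum_iA_i\partial_i^2\lambda=0$ and $\langle\lambda,\lambda\rangle=1/S_2=\lambda\,\partial_Y\lambda$. We also have $\langle R,\lambda\rangle=0$, and $\langle\xi,\eta\rangle=0$ follows by subtracting the two equations $S_1=0$. Together with \eqref{eq:der} and \eqref{eq:heun}, this yields
\[
\frac{\cL U}U=\frac{\cL R^h}{R^h}+\frac1{RD}\Big(\frac{\mathcal TE}{E}(\eta)-\frac{\mathcal TE}E(-\xi)\Big)=\frac{h(\nu-h)}R-\frac{h(\nu-h)}R=0 .
\]

Near $\Omega\times\{0\}$ we have $y^{1-2s}\partial_yU=2y^{2-2s}U_Y\to0$. We may therefore test the equation with $\psi^2(U-c)_+$, where $c>0$ and $\psi\in C_c^\infty(\R^{n+1})$. Letting $c\to0$ gives $\int y^{1-2s}\psi^2|\nabla U|^2\leqslant4\int y^{1-2s}U^2|\nabla\psi|^2<\infty$.

The function $U-\Ext u$ is continuous in $\overline\HH$, homogeneous of degree $s$, and zero on $\{y=0\}$. The function $b=y^s+\frac sn|X|^s$ has the same homogeneity and satisfies
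\[
4\cL b=-s^2y^{s-2}+s^2\,\frac{n-s}n\,|X|^{s-2}<0 .
\]
If $U\neq\Ext u$, one of the quotients $\pm(U-\Ext u)/b$ attains a positive maximum $m$ in $\HH$. Then $mb\mp(U-\Ext u)$ is a strict super-solution with an interior minimum, which is impossible. So $U=\Ext u$, and $(-\Delta)^su=0$ in $\Omega$ by \eqref{eq:DtN}.

Finally, for $x\in\Omega$ we have $d(x)=\sqrt\beta|x'|-\sqrt\alpha|x''|$, and hence
\[
\frac{u(x)}{d(x)^s}=\bigg(\frac{\sqrt\beta|x'|+\sqrt\alpha|x''|}{2\sqrt{\alpha\beta}\,|x|}\bigg)^sf_+(\eta).
\]
The right-hand side equals $1$ on $\partial\Omega\setminus\{0\}$.
\end{proof}

\section{A differential Harnack inequality}\label{sec:harnack}

The aim of this section is Proposition~\ref{prop:harnack}. Since $\partial_{x_1}U=2x_1U_A$ and $\partial_{x_n}U=2x_nU_B$, the first step is to show that $U_A$ and $U_B$ have a strict sign.

\begin{lem}\label{lem:hopf}
There are smooth positive functions $M_\pm$ on $[0,\alpha]\times[0,\beta]$, with $M_+(0,0)=\beta s$ and $M_-(0,0)=\alpha s$, such that
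\[
U_A=\frac{M_+(\xi,\eta)}{RD}\,U,\qquad U_B=-\frac{M_-(\xi,\eta)}{RD}\,U\qquad\text{for }Y>0 .
\]
\end{lem}

\begin{proof}
Let $\mu=\lambda E'/E-h$. This function is smooth on each of the intervals $[-\alpha,0]$ and $[0,\beta]$, with one-sided values $\mu(0^\pm)=\pm h$. By \eqref{eq:der}, the stated formulas hold with
\[
M_+=(\beta-\eta)\mu(\eta)-(\beta+\xi)\mu(-\xi),\qquad M_-=(\alpha+\eta)\mu(\eta)-(\alpha-\xi)\mu(-\xi).
\]
It remains to prove that $\mu>0$ on $(0,\beta]$ and $\mu<0$ on $[-\alpha,0)$. Equation \eqref{eq:heun} is equivalent to
\begin{equation}\label{eq:riccati}
\omega(\lambda\mu'+\mu^2)+\lambda(\delta-\nu\lambda)\mu=\varrho(\lambda):=h^2\alpha\beta-\big(e_-+h\delta-h^2(\beta-\alpha)\big)\lambda .
\end{equation}
By Lemma~\ref{lem:eigen}, $e_-+h\delta=(e_++e_-)/2\geqslant7h/20>h^2\beta$. Hence $\varrho(\beta)<0<\varrho(0)$, so the affine function $\varrho$ is decreasing and vanishes at some $\lambda_0\in(0,\beta)$. At the endpoints, \eqref{eq:riccati} reads $-q\beta\mu(\beta)=\varrho(\beta)$ and $-p\alpha\mu(-\alpha)=\varrho(-\alpha)$. Thus $\mu(\beta)>0>\mu(-\alpha)$.

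On each open interval choose $I>0$ with $I'/I=\mu/\lambda+(\delta-\nu\lambda)/\omega$. Then $(I\mu)'=I\varrho/(\lambda\omega)$. On $(0,\beta)$, the function $I\mu$ increases up to $\lambda_0$, then decreases, and is positive near both ends; so it is positive. On $(-\alpha,0)$ it decreases and is negative near $-\alpha$; so it is negative.
\end{proof}

\begin{lem}\label{lem:harnack}
Let $C_+=2+\alpha+\delta$ and $C_-=\beta+\frac{14}5$. Then, for $Y>0$,
\[
(\alpha R-A)\frac{U_{AA}}{U_A}\geqslant-C_+\qquad\text{and}\qquad(\beta R-B)\frac{U_{BB}}{U_B}\geqslant-C_- .
\]
\end{lem}

\begin{proof}
We begin with the first inequality. Put
\[
W=U_A,\qquad f=\log W,\qquad g=f_A,\qquad L=\alpha R-A,\qquad\zeta=Lg .
\]
By Lemma~\ref{lem:hopf} and \eqref{eq:coords}, $W$ is smooth and positive near the points of $\cO$ where $\eta>0$, and $Y^{-s}W$ is smooth and positive near those where $\xi>0$. Consequently $f_A$, $f_B$, $Yf_Y$ and $\zeta$ extend smoothly to $\cO$, and $Yf_Y\in\{0,s\}$ on $\{Y=0\}$. The function $\zeta$ is homogeneous of degree zero.

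Next we examine $\zeta$ as $D\to0$. Let $z=(\xi-\eta)/D\in[-1,1]$. By \eqref{eq:der}, the functions $R\xi_A$ and $R\eta_A$ are bounded and $R\,\partial_AD=-\beta z+O(D)$. Differentiating $f=\log U+\log M_+-\log R-\log D$, we obtain $Rg=\beta(s+z)/D+O(1)$. Since $L/R=zD+O(D^2)$ by \eqref{eq:coords},
\begin{equation}\label{eq:edge}
\zeta=\beta z(s+z)+O(D)\geqslant-\tfrac14+O(D).
\end{equation}

We now derive an equation for $\zeta$. Differentiating $\cL U=0$ in $A$ gives $(\cL+\partial_A)W=0$, that is, $(\cL+\partial_A)f+\langle f,f\rangle=0$. One more differentiation gives
\[
\cM g=-g^2,\qquad\text{where }\cM=\cL+2\partial_A+2\langle f,\cdot\,\rangle .
\]
As $W$ and $g$ are homogeneous of degrees $h-1$ and $-1$ in $(A,B,Y)$,
\[
\cM L=\alpha(\nu+1)-p-2-2Ag,\qquad\langle L,g\rangle=-\alpha g-Ag_A .
\]
Moreover $Lg_A=\zeta_A+\beta g$. Setting $C_0=p+2-(\nu-1)\alpha=2+\alpha+\delta$, we conclude that
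\begin{equation}\label{eq:zeta}
\cM\zeta+\frac{2A}L\,\zeta_A=-\frac\zeta L\Big(\zeta+C_0+\frac{2A}L(\zeta+\beta)\Big)\qquad\text{in }\cO\cap\{L\neq0\}.
\end{equation}

We claim that $\zeta\geqslant-C$ for every constant $C$ such that
\begin{equation}\label{eq:C}
C\geqslant\max\{1,C_0\}\qquad\text{and}\qquad C+C_0\geqslant2 .
\end{equation}
If not, by \eqref{eq:edge} and homogeneity, $\zeta$ attains its minimum over $\cO$ at a point where $\zeta<-C$. In particular $L\neq0$ there. In each variable that is positive at this point, $\zeta$ has zero first derivative and non-negative second derivative. In each variable that vanishes, the first derivative of $\zeta$ is non-negative, its coefficient in $\cM$ is positive, and the coefficient of the second derivative is zero. Hence the left-hand side of \eqref{eq:zeta} is non-negative.

If $L>0$, the bracket in \eqref{eq:zeta} is negative and $-\zeta/L>0$. If $L<0$, then $|L|\leqslant A$, so the bracket is at least $\zeta+C_0-2(\zeta+\beta)>C+C_0-2\geqslant0$, while $-\zeta/L<0$. In both cases the right-hand side is negative. This contradiction proves the claim, and $C=C_+$ satisfies \eqref{eq:C}.

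For the second inequality we take $W=-U_B$ and exchange $(A,p,\alpha)$ with $(B,q,\beta)$. Now $Rf_B=-\alpha(s+z)/D+O(1)$ and $(\beta R-B)/R=-zD+O(D^2)$, so \eqref{eq:edge} holds with $\alpha$ in place of $\beta$. The rest of the argument is unchanged, with $C_0=2+\beta-\delta$. By \eqref{eq:delta}, the constant $C=C_-$ satisfies \eqref{eq:C}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:harnack}]
Take $W=U_A$, so that $\partial_{x_1}W=2x_1U_{AA}$, and use Lemmas~\ref{lem:hopf} and~\ref{lem:harnack} together with $C_+\leqslant5$.
\end{proof}

\section{A family of barriers}\label{sec:barriers}

We now embed $U$ in a foliation made of super-solutions above $U$ and sub-solutions below it. Property (iv) below takes the place of the free boundary condition for the leaves.

\begin{lem}\label{lem:field}
There are functions $V_t:\HH\to(0,\infty)$, $t\in\R$, with $V_0=U$ and the following properties.
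\begin{enumerate}[(i)]
\item $V_t(X)$ and $\nabla V_t(X)$ are continuous in $(X,t)\in\HH\times\R$, and smooth for $t\neq0$.
\item $\partial_tV_t>0$ and $t\,\cL V_t<0$ for $t\neq0$, and $t\mapsto V_t(X)$ maps $\R$ onto $(0,\infty)$.
\item $\nabla^2V_t$ and $\nabla\partial_tV_t/\partial_tV_t$ are bounded on $K\times\{0<|t|\leqslant T\}$, for every compact $K\subset\HH$ and every $T>0$.
\item For $\theta>0$, let $N(x,y,\theta)=y^{1-s}(\partial_yV_t)(x,y)$, where $t$ is determined by $V_t(x,y)=\theta y^s$. Then, with $C$ independent of $(x,y,\theta)$,
\[
|N|\leqslant\frac{C\theta}{1+\theta^{2/s}},\qquad\text{and}\qquad\lim_{y\to0}N(x,y,\theta)=\frac{2s\theta}{1+4\theta^{2/s}}\quad\text{for }x\neq0 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $j=2\nu/5\geqslant4$. By \eqref{eq:delta}, $j\alpha\geqslant12/7$ and $j\beta\geqslant32/25$. Let $\kappa$ and $\phi$ be given by Lemma~\ref{lem:profile}, and let $\tilde\kappa$ and $\tilde\phi$ be given by the same lemma with $\alpha$ and $\beta$ exchanged. For $t>0$ define
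\[
V_t=U\Big(A+t\,\phi\Big(\frac{\kappa A+B+Y}t\Big),B,Y\Big),\qquad
V_{-t}=U\Big(A,\,B+t\,\tilde\phi\Big(\frac{A+\tilde\kappa B+Y}t\Big),Y\Big).
\]
We call the argument of $U$ in these formulas the \emph{shifted point}. We treat $V_t$ and indicate the changes for $V_{-t}$. Write
\[
S=\kappa A+B+Y,\qquad\phi_t(S)=t\phi(S/t),\qquad F=A+\phi_t(S),\qquad\tau=-\phi_t'(S).
\]
The relations \eqref{eq:prof1} and \eqref{eq:prof2} are scale invariant, so they also hold for $\phi_t$.

\emph{Step 1: the differential inequality.} Let $W=U_A$, and evaluate $W$ and its derivatives at the shifted point. By the chain rule, and since $\cL U=0$ at that point,
\begin{align*}
\cL V_t={}&\big(A(1-\kappa\tau)^2+(B+Y)\tau^2-F\big)W_A-2\tau(BW_B+YW_Y)\\
&+\big((\kappa^2A+B+Y)\phi_t''-(p\kappa+q+1-s)\tau\big)W .
\end{align*}
Homogeneity gives $BW_B+YW_Y=(h-1)W-FW_A$. Therefore
\begin{equation}\label{eq:LV}
\cL V_t=Z\,W_A+\big((\kappa^2A+B+Y)\phi_t''-(p\kappa+q-1)\tau\big)W,
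\end{equation}
where
\[
Z=A(1-\kappa\tau)^2+(B+Y)\tau^2-(1-2\tau)F=(1-\kappa)\tau(2-\kappa\tau)A+S\tau^2-(1-2\tau)\phi_t .
\]
The definition of $\kappa$ gives $\beta+\alpha\kappa=2j\alpha(1-\kappa)$. With $\varepsilon=\tau(2-\kappa\tau)/(2j\alpha)$, it follows from \eqref{eq:prof2} that
\[
Z=\varepsilon\big((\beta+\alpha\kappa)A+\beta\phi_t-\alpha S\big)=-\varepsilon\big(\alpha(F+B+Y)-F\big).
\]
The last bracket is the value of $\alpha R-A$ at the shifted point. Since $0<\varepsilon\leqslant\tau/(j\alpha)$, Lemma~\ref{lem:harnack} shows that $ZW_A/W\leqslant C_+\tau/(j\alpha)$. Also $(\kappa^2A+B+Y)\phi_t''\leqslant S\phi_t''\leqslant(j+1)\tau$ by \eqref{eq:prof1}. Hence \eqref{eq:LV} implies
\[
\frac{\cL V_t}{\tau\,U_A}\leqslant\frac p{(2j+1)\alpha}+\frac{C_+}{j\alpha}-(\nu-j-2).
\]
We have $\nu-j-2\geqslant4$. By \eqref{eq:delta}, $p/\alpha=\nu+\delta/\alpha\leqslant\nu+4$ and $C_+/\alpha\leqslant29/3$, so
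\[
\frac p{(2j+1)\alpha}+\frac{C_+}{j\alpha}\leqslant\frac{\nu+4}{\frac45\nu+1}+\frac{29}{12}\leqslant\frac{14}9+\frac{29}{12}=\frac{143}{36}<4 .
\]
As $U_A>0$, we get $\cL V_t<0$. The computation for $V_{-t}$ is the same, with $(A,p,\alpha,C_+)$ and $(B,q,\beta,C_-)$ exchanged. In that case
\[
\frac q{(2j+1)\beta}+\frac{C_-}{j\beta}<\frac2{j\beta}+\frac1j+\frac{14}{5j\beta}\leqslant\frac{25}{16}+\frac14+\frac{35}{16}=4,
\]
and $U_B<0$ gives $\cL V_{-t}>0$.

\emph{Step 2: the dependence on $t$.} On compact subsets of $\HH$ the function $S$ is bounded away from zero. Thus $\phi_t(S)$ and $\tau$ tend to zero locally uniformly as $t\to0$, which proves (i), and $\phi_t''$ is locally bounded by \eqref{eq:prof1}. Next,
\[
\partial_tV_t=W(F,B,Y)\,\gamma(S/t),\qquad\text{where }\gamma(\sigma)=\phi(\sigma)-\sigma\phi'(\sigma)>0,
\]
and $|\sigma\gamma'(\sigma)|=\sigma^2\phi''(\sigma)\leqslant(j+1)\gamma(\sigma)$. Together with Lemma~\ref{lem:hopf}, this gives $\partial_tV_t>0$ and (iii). For negative parameters the same holds with $-U_B$ in place of $W$.

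As $t\to\infty$ the shifts tend to infinity. By \eqref{eq:poly}, at the shifted point of $V_t$ we then have $\eta\to\beta$, so $V_t\to\infty$. At the shifted point of $V_{-t}$ we have $\xi\to\alpha$, so $\eta=O(1/R)$ by \eqref{eq:coords} and $V_{-t}=O(R^{-h})\to0$. This completes the proof of (ii).

\emph{Step 3: the vertical derivative.} Now $t\in\R$, and $\xi,\eta,R,D$ refer to the shifted point. By \eqref{eq:coords}, \eqref{eq:der} and Lemma~\ref{lem:hopf},
\[
\frac{YU_Y}U=\frac\xi D\big(s+O(\eta)\big),\qquad\frac{Y(|U_A|+|U_B|)}U=O\Big(\frac{\xi\eta}D\Big).
\]
Put $\rho=\sqrt{\eta/\xi}$. Since $\phi'$ and $\tilde\phi'$ are bounded, we obtain, uniformly in $X$ and $t$,
\[
N=\theta\,\frac{y\,\partial_yV_t}{V_t}=\theta\,\frac{2s+O(\eta)}{1+\rho^2},\qquad\text{while}\qquad\theta=\frac{V_t}{y^s}=\Big(\frac\rho2\Big)^sf_+(\eta)f_-(\xi).
\]
Thus $\rho$ is comparable to $\theta^{1/s}$, and the bound in (iv) follows. If $x\neq0$ and $\theta$ are fixed and $y\to0$, then $\xi\eta\leqslant y^2/|x|^2\to0$, while $\eta/\xi$ stays between two positive constants. Hence $\xi,\eta\to0$ and $\rho\to2\theta^{1/s}$, which gives the limit in (iv).
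\end{proof}

\section{Minimality for the fractional one-phase problem}\label{sec:min}

We first prove minimality for the extended energy, and then return to \eqref{eq:min}. The relevant constant is
\begin{equation}\label{eq:Lambda}
\Lambda_s:=k_s\Gamma(1+s)^2=\frac{2^{1-2s}\pi s^2}{\sin\pi s}=2\int_0^\infty\frac{2s\theta}{1+4\theta^{2/s}}\dd\theta,
\end{equation}
where the last equality comes from the substitution $\theta=(\rho/2)^s$.

\begin{prop}\label{prop:cal}
There is a function $G_*:\HH\times\R\to[0,\infty)$, positive outside the graph of $U$, such that for every $\Phi\in\cX$, with trace $\varphi$,
\begin{multline}\label{eq:cal}
\int_\HH y^{1-2s}\big(|\nabla(U+\Phi)|^2-|\nabla U|^2\big)\dd X+\Lambda_s\int_{\R^n}\big(\chi_{\{u+\varphi>0\}}-\chi_{\{u>0\}}\big)\dd x\\
\geqslant\int_\HH y^{1-2s}G_*(X,U+\Phi)\dd X .
\end{multline}
\end{prop}

\begin{proof}
\emph{Step 1: the calibration.} For $(X,v)\in\HH\times(0,\infty)$, let $t$ be the unique number with $V_t(X)=v$, and set
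\[
\bp(X,v)=\nabla V_t(X),\qquad g(X,v)=-4\cL V_t(X).
\]
By Lemma~\ref{lem:field}, $\bp$ is continuous and $g$ has the sign of $v-U(X)$. Outside the graph of $U$, the field $\bp$ is smooth, with locally bounded derivatives
\[
\partial_v\bp=\frac{\nabla\partial_tV_t}{\partial_tV_t},\qquad \nabla_X\bp=\nabla^2V_t-\partial_v\bp\otimes\bp .
\]
In particular, $y^{2s-1}\dive_X(y^{1-2s}\bp)+\frac12\partial_v|\bp|^2=-g$ there. Define
\[
\bQ(X,v)=\int_{U(X)}^v\bp(X,v')\dd v',\qquad G(X,v)=2\int_{U(X)}^vg(X,v')\dd v' .
\]
By dominated convergence, $\bQ$ is of class $C^1$ in $\HH\times(0,\infty)$. Since $\bp(X,U(X))=\nabla U(X)$,
\[
2y^{2s-1}\dive_X(y^{1-2s}\bQ)=-|\bp|^2-|\nabla U|^2-G .
\]
Let $w\in H^1_{\rm loc}(\HH)$ be locally bounded away from $0$ and $\infty$. The chain rule and the inequality $2\bp\cdot\nabla w-|\bp|^2\leqslant|\nabla w|^2$ give
\begin{equation}\label{eq:div}
2\dive\big(y^{1-2s}\bQ(X,w(X))\big)\leqslant y^{1-2s}\big(|\nabla w|^2-|\nabla U|^2-G(X,w)\big).
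\end{equation}
The function $G(X,v)$ vanishes at $v=U(X)$ and increases strictly as $v$ moves away from this value. We let $G_*(X,v)=G(X,v_*)$, where $v_*$ is the point of $[U(X)/2,U(X)+1]$ closest to $v$.

\emph{Step 2: reduction to good competitors.} Let $w=U+\Phi$, with $\Phi=0$ for $|X|>r$, and put $m=1+\sup_{|X|<2r}U$. For small $\varepsilon>0$, \eqref{eq:lower} gives $\varepsilon y^{2s}\leqslant U/2$ in $\{|X|<2r\}$. In this set we replace $w$ by
\[
w_\varepsilon=\min\big\{\max\{w,\varepsilon y^{2s}\},m\big\}.
\]
This changes neither the values for $|X|>r$ nor the positivity set of the trace. It raises the weighted Dirichlet energy by at most $O(\varepsilon^2)$, and $G(X,w_\varepsilon)\geqslant G_*(X,w)$. It is therefore enough to prove \eqref{eq:cal}, with $G$ in place of $G_*$, when $\varepsilon y^{2s}\leqslant w\leqslant m$ in $\{|X|<2r\}$.

\emph{Step 3: the flux through $\{y=0\}$.} The field $\bQ(X,w(X))$ vanishes for $|X|>r$. We integrate \eqref{eq:div} over $\{y>y_0\}$ and substitute $v'=\theta y_0^s$ in the boundary term. The result is
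\begin{equation}\label{eq:flux}
\int_{\{y>y_0\}}y^{1-2s}\big(|\nabla w|^2-|\nabla U|^2-G(X,w)\big)\dd X
\geqslant-2\int_{|x|<r}\int_{y_0^{-s}U(x,y_0)}^{y_0^{-s}w(x,y_0)}N(x,y_0,\theta)\dd\theta\dd x .
\end{equation}
For almost every $x$, the Cauchy--Schwarz inequality gives
\[
|w(x,y_0)-w(x,0)|\leqslant\frac{y_0^s}{\sqrt{2s}}\Big(\int_0^{y_0}y^{1-2s}|\partial_yw(x,y)|^2\dd y\Big)^{1/2}=o(y_0^s)\qquad\text{as }y_0\to0 .
\]
Hence $y_0^{-s}w(x,y_0)$ tends to $\infty$ if $w(x,0)>0$, and to $0$ if $w(x,0)=0$. The same applies to $U$. The majorant in Lemma~\ref{lem:field}(iv) is integrable on $(0,\infty)$ because $s<1$. By dominated convergence and \eqref{eq:Lambda}, the right-hand side of \eqref{eq:flux} therefore converges to
\[
-\Lambda_s\int_{\R^n}\big(\chi_{\{w(\cdot,0)>0\}}-\chi_{\{u>0\}}\big)\dd x .
\]
On the left-hand side we use Lemma~\ref{lem:cone} for the gradient terms and monotone convergence for $G$. This proves \eqref{eq:cal}.
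\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is contained in Lemma~\ref{lem:cone}. For part (ii), we first check that
\begin{equation}\label{eq:cross}
\int_\HH y^{1-2s}\nabla U\cdot\nabla\Phi\dd X=k_s\,\cE(u,\Phi(\cdot,0))\qquad\text{for all }\Phi\in\cX .
\end{equation}
Suppose that $\Phi=0$ for $|X|>r$, and choose $\psi\in C_c^\infty(\R^n)$ with $\psi=1$ in $\{|x|<2r\}$. By Lemma~\ref{lem:cone}, $\psi u\in H^s(\R^n)$ and $U=\Ext(\psi u)+\Ext((1-\psi)u)$. To the first summand we apply \eqref{eq:isom}. Near the support of $\Phi$, the second summand is $y^{2s}$ times a smooth function of $(x,y^2)$, so we can integrate by parts and use \eqref{eq:DtN}. Adding the two identities gives \eqref{eq:cross}.

Now let $\varphi\in H^s(\R^n)$ have compact support. Take $\Phi_r(X)=\psi(X/r)\,\Ext\varphi(X)$, where now $\psi\in C_c^\infty(\R^{n+1})$ equals $1$ in the unit ball. For large $r$, the trace of $\Phi_r\in\cX$ is $\varphi$. Since $\Ext\varphi=O(|X|^{-n})$ at infinity, \eqref{eq:isom} shows that
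\[
\int_\HH y^{1-2s}|\nabla\Phi_r|^2\dd X\to k_s\,\cE(\varphi,\varphi)\qquad\text{as }r\to\infty .
\]
We insert $\Phi_r$ in \eqref{eq:cal}, use \eqref{eq:cross} and \eqref{eq:Lambda}, and let $r\to\infty$. We find that the left-hand side of \eqref{eq:min} is at least
\[
\frac1{k_s}\int_\HH y^{1-2s}G_*(X,U+\Ext\varphi)\dd X,
\]
which is positive unless $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Let $u$ be given by Theorem~\ref{thm:main} in $\R^{20}$. Its free boundary is a cone that is smooth away from the origin and is not a hyperplane. So its singular set is $\{0\}$, and $n_s^*\leqslant20$.

For $n>20$, regard $u$ and $U$ as functions that do not depend on the last $n-20$ variables of $x$. Given $\Phi\in\cX$ in dimension $n$, apply Proposition~\ref{prop:cal} for almost every value of these variables and integrate. The derivatives of $\Phi$ in the additional directions only increase the energy, so the left-hand side of \eqref{eq:cal} is non-negative in dimension $n$. The previous proof then gives \eqref{eq:min}. The singular set of this minimiser is $\{0\}\times\R^{n-20}$.
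\end{proof}

\appendix
\section{Technical lemmas}\label{sec:app}

The first lemma selects the aperture of the cone. For $\delta$ as in \eqref{eq:delta}, consider the operators
\[
\cD_\pm f=\lambda\,\omega(\pm\lambda)f''+\big((1\pm s)\,\omega(\pm\lambda)+\lambda(\pm\delta-\nu\lambda)\big)f'
\]
on the intervals $I_+=[0,\beta]$ and $I_-=[0,\alpha]$, respectively.

\begin{lem}\label{lem:eigen}
There exist $\delta\in[-\frac45,\frac{12}7]$, numbers $e_+\geqslant7h/10$ and $e_-\geqslant0$ with $e_+-e_-=s\delta$, and positive analytic functions $f_\pm$ on $I_\pm$ with $f_\pm(0)=1$, such that
\begin{equation}\label{eq:eigen}
-\cD_+f_++h(\nu+h)\lambda f_+=e_+f_+,\qquad\cD_-f_-+h(\nu-h)\lambda f_-=e_-f_- .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: principal eigenvalues.} Fix $\delta$ as in \eqref{eq:delta}. We have $\cD_\pm f=(a_\pm f')'/m_\pm$, where
\[
m_\pm=\lambda^{\pm s}(\alpha\pm\lambda)^{p-1}(\beta\mp\lambda)^{q-1},\qquad a_\pm=\lambda\,\omega(\pm\lambda)\,m_\pm .
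\]
Define $e_\pm=e_\pm(\delta)$ by
\begin{equation}\label{eq:rayleigh}
\pm e_\pm=\inf\Big\{\int_{I_\pm}\big(a_\pm f'^2\pm h(\nu\pm h)\lambda\,m_\pm f^2\big)\dd\lambda\ \text{ s.t. }\int_{I_\pm}m_\pm f^2\dd\lambda=1\Big\},
\end{equation}
with no boundary condition on $f$. At distance $z$ from an endpoint, $m_\pm$ and $a_\pm$ are comparable to $z^{\gamma-1}$ and $z^\gamma$, where $\gamma\in\{1\pm s,p,q\}$ is positive. By the Cauchy--Schwarz inequality, a minimising sequence satisfies $f^2\leqslant C(1+\int_z^1t^{-\gamma}\dd t)$, and this bound is integrable against $m_\pm$. Hence there is a non-negative minimiser $f_\pm$. It solves \eqref{eq:eigen}, it is positive in the interior, and $a_\pm f_\pm'\to0$ at both endpoints.

Each endpoint is a regular singular point with exponents $0$ and $1-\gamma$. As $\gamma>0$, there is an analytic solution that does not vanish there. By Abel's formula, $a_\pm f'$ has a non-zero limit for every solution $f$ independent of this one. So $f_\pm$ is analytic and positive on the closed interval, and we rescale it so that $f_\pm(0)=1$.

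Mapping $I_\pm$ onto $[0,1]$ in \eqref{eq:rayleigh} shows that $e_\pm$ is continuous in $\delta$, and a constant test function shows that $e_-\geqslant0$. Multiplying \eqref{eq:eigen} by $m_\pm g$, with $g$ smooth and positive on $I_\pm$, and integrating by parts gives Barta's inequalities
\begin{equation}\label{eq:barta}
e_+\geqslant\inf_{I_+}\Big(-\frac{\cD_+g}g+h\nu\lambda\Big),\qquad e_-\leqslant\sup_{I_-}\Big(\frac{\cD_-g}g+h\nu\lambda\Big).
\end{equation}
We will prove that $e_+\geqslant7h/10$ for every $\delta$, and that $e_+-e_--s\delta$ is non-negative at $\delta=-4/5$ and negative at $\delta=12/7$. The lemma then follows from the intermediate value theorem. In Steps 2 and 3 we write $z=\nu\lambda$.

\emph{Step 2: the lower bound for $e_+$.} For $g=(1+b\lambda)^{-h}$ with $b>0$,
\[
-\frac{\cD_+g}{hg}+\nu\lambda=\frac{b\,\omega(\lambda)(1+s+hb\lambda)}{(1+b\lambda)^2}+\frac{(\nu+b\delta)\lambda}{1+b\lambda}.
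\]
Since $\nu\beta\in[\frac{16}5,\frac{40}7]$, we have $\nu\alpha\beta\geqslant\nu\beta(1-\nu\beta/10)\geqslant13/6$, and so $\nu\omega(\lambda)\geqslant\frac{13}6-z-\frac{z^2}{10}$. Choose $b=\nu/3$ and note that $1+\delta/3\geqslant11/15$. The right-hand side above is then at least
\[
\frac{\frac13\big(\frac{13}6-z-\frac{z^2}{10}\big)+\frac{11}{15}z\big(1+\frac z3\big)}{(1+\frac z3)^2}=\frac7{10}+\frac{1-3z+6z^2}{45(1+\frac z3)^2}\geqslant\frac7{10}.
\]
By \eqref{eq:barta}, $e_+\geqslant7h/10$.

\emph{Step 3: the case $\delta=-4/5$.} For $g=(1+b\lambda)^h$,
\[
\frac{\cD_-g}{hg}+\nu\lambda=\frac{b\,\omega(-\lambda)(1-s-hb\lambda)}{(1+b\lambda)^2}+\frac{(\nu-b\delta)\lambda}{1+b\lambda}.
\]
Here $\nu\omega(-\lambda)\leqslant\nu(\beta+\lambda)=\frac{16}5+z$. With $b=2\nu/3$, the right-hand side is at most
\[
\frac{\frac{32}{15}+\frac23z}{(1+\frac23z)^2}+\frac{\frac{23}{15}z}{1+\frac23z}\leqslant\frac{\frac{23}{10}+\frac{23}{15}z}{1+\frac23z}=\frac{23}{10}.
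\]
Thus $e_+-e_-\geqslant(\frac7{10}-\frac{23}{10})h=s\delta$.

\emph{Step 4: the case $\delta=12/7$.} Let $\bar z$ be the mean of $\nu\lambda$ on $I_+$ with respect to the weight $m_+$. A constant test function in \eqref{eq:rayleigh} gives $e_+\leqslant h(1+h/\nu)\bar z\leqslant\frac{21}{20}h\bar z$. The function $\cD_+\lambda=(1+s)\omega(\lambda)+\lambda(\delta-\nu\lambda)$ has mean zero, and $(1+s)\omega(\lambda)\leqslant2(\beta-\lambda)$. By Jensen's inequality,
\[
\bar z(\bar z-\delta)\leqslant2(4+\delta-\bar z),\qquad\text{that is,}\qquad\bar z^2+\tfrac27\bar z\leqslant\tfrac{80}7 .
\]
Hence $\bar z<13/4$, and $e_+-e_-\leqslant e_+<\frac{273}{80}h<\frac{24}7h=s\delta$.
\end{proof}

The second lemma provides the profile of the barriers.

\begin{lem}\label{lem:profile}
Let $\alpha,\beta,j>0$ satisfy $\alpha+\beta=1$ and $(2j+1)\alpha>1$, and put $\kappa=1-\frac1{(2j+1)\alpha}$. There is a smooth function $\phi:(0,\infty)\to(0,1)$, with $\phi(0^+)=1$ and $\phi'(\infty)=0$, such that $\tau=-\phi'(S)$ satisfies
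\begin{equation}\label{eq:prof1}
0<\tau<2/\kappa,\qquad0<S\phi''(S)\leqslant(j+1)\tau,
\end{equation}
and
\begin{equation}\label{eq:prof2}
(1-2\tau+\beta\varepsilon)\,\phi(S)=(\tau^2+\alpha\varepsilon)\,S,\qquad\text{where }\varepsilon=\frac{\tau(2-\kappa\tau)}{2j\alpha}.
\end{equation}
\end{lem}

\begin{proof}
We use $\tau$ as the independent variable. The polynomial
\[
P(\tau)=1-2\tau+\beta\varepsilon=1-\Big(2-\frac\beta{j\alpha}\Big)\tau-\frac{\beta\kappa}{2j\alpha}\tau^2
\]
is concave and decreasing on $[0,\infty)$, because $2j\alpha>\beta$. It is negative at $2/\kappa$, so it has a root $\tau_*\in(0,2/\kappa)$. On $[0,\tau_*)$ let
\[
\Psi(\tau)=\frac{\tau^2+\alpha\varepsilon}{P(\tau)}=\frac{2\tau+(2j-\kappa)\tau^2}{2j\,P(\tau)}.
\]
Since $\kappa<2j$, this is a product of non-negative, increasing, convex functions. Hence $\Psi$ is increasing and convex, with $\Psi(0)=0$, $\Psi'(0)=1/j$ and $\Psi(\tau_*^-)=\infty$. Define
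\[
\gamma(\tau)=\exp\Big(-\int_\tau^{\tau_*}\frac{\dd\sigma}{\sigma+\Psi(\sigma)}\Big),\qquad S=\frac\gamma{\tau+\Psi}=\frac{\dd\gamma}{\dd\tau},\qquad\phi=\gamma-\tau S=S\Psi .
\]
Then $\frac{\dd}{\dd\tau}\log S=-\Psi'/(\tau+\Psi)$, which is negative and asymptotic to $-1/((j+1)\tau)$ as $\tau\to0$. Moreover $S\to0$ and $\phi\to1$ as $\tau\to\tau_*$. So $S$ is a decreasing diffeomorphism from $(0,\tau_*)$ onto $(0,\infty)$, and we may regard $\phi$ as a function of $S$. It satisfies $0<\phi<\gamma<1$ and $\phi'(S)=-\tau$, and the identity $\phi=S\Psi$ is \eqref{eq:prof2}. Finally, convexity gives $\Psi'\geqslant1/j$ and $\Psi\leqslant\tau\Psi'$, whence
\[
0<S\phi''(S)=\frac{\tau+\Psi}{\Psi'}\leqslant(j+1)\tau .\qedhere
\]
\end{proof}

\end{document}
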